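\documentclass{llncs}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{boxedminipage}
\usepackage{microtype}
\usepackage{hyperref}

\newcommand{\problemdef}[3]{
	\begin{center}
		\begin{boxedminipage}{.99\textwidth}
			\textsc{{#1}}\\[2pt]
			\begin{tabular}{ r p{0.8\textwidth}}
				\textit{~~~~Instance:} & {#2}\\
				\textit{Task:} & {#3}
			\end{tabular}
		\end{boxedminipage}
	\end{center}
}
\newcommand{\NP}{{\sf NP}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\clm}[2]{\medskip\noindent{\bf Claim #1. }{\em #2}\par\smallskip\noindent}

\title{Independent Odd Cycle Transversal and Weighted $H$-Colouring for Graphs of Diameter~$2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The {\sc Independent Odd Cycle Transversal} problem asks for a small independent set whose removal leaves a bipartite graph.
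For graphs of diameter~$2$, the analogous problem for forests is known to be polynomial-time solvable.
In contrast, the best published algorithm that merely decides whether a transversal exists, that is, solves {\sc $3$-Colouring}, takes $2^{O(n^{1/3}\log^2 n)}$ time.
We determine the structure of the set of {\em all} $3$-colourings of a graph of diameter~$2$: there is a list of polynomially many vertex sets, computable in polynomial time, that contains a colour class of every $3$-colouring.
We extend this description to homomorphisms to an arbitrary fixed graph~$H$ with no $4$-cycle.
For every such~$H$, we obtain polynomial-time algorithms that find a minimum cost $H$-colouring of a graph of diameter~$2$ and count its $H$-colourings exactly, with arbitrary lists and vertex weights.
In particular, {\sc Independent Odd Cycle Transversal} is polynomial-time solvable for graphs of diameter~$2$.
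Finally, we prove that for every $k\geq 4$, {\sc $k$-Colouring} is \NP-complete even for triangle-free graphs of diameter~$2$.
\end{abstract}

\section{Introduction}\label{s-intro}

A basic way of simplifying a graph is to remove an independent set from it.
An independent set~$S$ of a graph~$G$ is an {\em independent feedback vertex set} if $G-S$ is a forest, and an {\em independent odd cycle transversal} if $G-S$ is bipartite.
Sets of the second kind are exactly the colour classes of the $3$-colourings of~$G$.
Thus the following problem is an optimisation version of {\sc $3$-Colouring}.

\problemdef{Independent Odd Cycle Transversal}{a graph~$G$ and an integer $k\geq 0$.}{decide if~$G$ has an independent odd cycle transversal with at most~$k$ vertices.}

Bonamy, Dabrowski, Feghali, Johnson and Paulusma~\cite{BDFJP19} set out to compare this problem with {\sc Independent Feedback Vertex Set} and {\sc $3$-Colouring} on restricted inputs.
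They showed that both optimisation problems are polynomial-time solvable for $P_5$-free graphs.
In this paper we make the comparison for graphs of bounded {\em diameter}, which is the largest distance between two vertices.

We work in a more general setting.
All graphs are finite and have no loops or multiple edges.
An {\em $H$-colouring} of~$G$ is a map $\varphi:V(G)\to V(H)$ that takes adjacent vertices to adjacent vertices.
We call the vertices of~$H$ {\em colours}, and we call the sets~$\varphi^{-1}(c)$, which may be empty, {\em colour classes}.
A $3$-colouring is a $K_3$-colouring with colours $1,2,3$.
For each fixed graph~$H$ we consider two problems.

\problemdef{Minimum Cost $H$-Colouring}{a graph~$G$ and a function $w:V(G)\times V(H)\to\mathbb{Q}\cup\{\infty\}$.}{find an $H$-colouring~$\varphi$ of~$G$ that minimises $\sum_{v}w(v,\varphi(v))$, or report that~$G$ has no $H$-colouring.}

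\problemdef{Weighted \#$H$-Colouring}{a graph~$G$ and a function $w:V(G)\times V(H)\to\mathbb{Q}$.}{compute the sum of $\prod_{v}w(v,\varphi(v))$ over all $H$-colourings~$\varphi$ of~$G$.}

\noindent
Lists of permitted colours can be expressed by infinite costs or zero weights, so both problems generalise {\sc List $H$-Colouring}.

\subsection{Related Work}

Yang and Yuan~\cite{YY06} characterised the graphs of diameter~$2$ that have an independent feedback vertex set.
Building on this, Bonamy et~al.~\cite{BDFJP18} proved that {\sc Independent Feedback Vertex Set} is polynomial-time solvable for diameter~$2$ and \NP-complete for diameter~$3$.
They pointed out that their approach does not work for {\sc $3$-Colouring}.

Adding a vertex adjacent to all others shows that {\sc $k$-Colouring} is \NP-complete for graphs of diameter~$2$ if $k\geq 4$.
Mertzios and Spirakis~\cite{MS16} proved that {\sc $3$-Colouring} is \NP-complete for diameter~$3$, even for triangle-free graphs.
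For diameter~$2$ they gave a $2^{O(\sqrt{n\log n})}$-time algorithm, which D\k{e}bski, Piecyk and Rz\k{a}\.zewski~\cite{DPR22} improved to $2^{O(n^{1/3}\log^2 n)}$.
Polynomial-time algorithms are known when certain short cycles are also forbidden~\cite{KS23,MPS22,Mu26}, and the general case is stated as open in~\cite{GKS26,Mu26}.
For other targets, Piecyk~\cite{Pi24} showed that the existence of an $H$-colouring of a graph of diameter~$2$ can be decided in polynomial time if~$H$ is triangle-free.

The usual approach to {\sc $3$-Colouring} is to branch until every vertex has at most two available colours and then to solve an instance of {\sc $2$-Satisfiability}~\cite{Ed86}.
This last step does not extend to optimisation or counting, as the corresponding versions of {\sc $2$-Satisfiability} are \NP-hard.
D\k{e}bski et~al.~\cite{DPR22} raise the question of extending their algorithms to weighted problems, and single out {\sc Independent Odd Cycle Transversal}.

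\subsection{Our Contribution}

A graph is {\em square-free} if it has no $4$-cycle as a subgraph, induced or not.
Equivalently, any two of its vertices have at most one common neighbour.
Our main result (Theorem~\ref{t-main}) is that {\em for every square-free graph~$H$, both {\sc Minimum Cost $H$-Colouring} and {\sc Weighted \#$H$-Colouring} are polynomial-time solvable for graphs of diameter at most~$2$.}
The case $H=K_3$ includes {\sc Independent Odd Cycle Transversal} and the problem of counting $3$-colourings.

We begin in Section~\ref{s-hard} with the limits of such a result.
We show that for $k\geq 4$, {\sc $k$-Colouring} remains \NP-complete for triangle-free graphs of diameter~$2$.
This answers a question of Martin, Paulusma and Smith~\cite{MPS22}.

In Section~\ref{s-classes} we prove the structural theorem behind our algorithms.
A graph of diameter~$2$ can have exponentially many $3$-colourings: take many triangles that share one vertex.
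In this example all the colourings have a colour class in common.
We show that, up to a polynomial factor, this is the only way in which many colourings can arise.
Namely, polynomially many sets suffice to provide one colour class of every $3$-colouring, and these sets can be found in polynomial time.

In Section~\ref{s-square} we extend this description to all square-free targets, and in Section~\ref{s-weights} we deduce the algorithms.
In Section~\ref{s-con} we compare the resulting complexities and give some open problems.

Throughout, $N(v)$ is the set of neighbours of a vertex~$v$, and $N[v]=N(v)\cup\{v\}$.
A vertex is {\em universal} if it is adjacent to every other vertex.

\section{Hardness for Four or More Colours}\label{s-hard}

The usual reduction for $k\geq 4$ adds a universal vertex and so creates triangles.
We avoid them by enlarging the construction of Mycielski~\cite{My55}.

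\begin{theorem}\label{t-hard}
For every $k\geq 4$, {\sc $k$-Colouring} is \NP-complete for triangle-free graphs of diameter~$2$.
\end{theorem}

\begin{proof}
The problem is in \NP.
We reduce from {\sc $(k-1)$-Colouring} for triangle-free graphs, which is \NP-complete~\cite{MP96}.
Let~$G$ be triangle-free.
Let~${\cal S}$ consist of all independent sets of~$G$ of size at most~$2$, including the empty set, and all sets~$N(x)$ with $x\in V(G)$.
Every member of~${\cal S}$ is independent.
We obtain~$G'$ from~$G$ by adding
\begin{itemize}
\item for each $x\in V(G)$, a vertex~$\hat{x}$ adjacent to~$x$;
\item for each $S\in{\cal S}$, a vertex~$w_S$ adjacent to every $x\in S$ and to every~$\hat{x}$ with $x\notin S$;
\item a vertex~$z$ adjacent to every~$w_S$.
\end{itemize}
The neighbourhood of each~$w_S$ is independent.
Deleting all the vertices~$w_S$ leaves~$G$ with some pendant vertices and one isolated vertex.
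Hence~$G'$ is triangle-free.

We now check the distances.
Any two vertices $w_S,w_T$ are adjacent to~$z$.
Each~$w_S$ is adjacent to one end of each edge~$x\hat{x}$.
The vertex~$w_\emptyset$ is adjacent to~$z$ and to every~$\hat{x}$.
The vertex~$w_{\{x\}}$ is adjacent to~$x$, to~$z$ and to every~$\hat{y}$ with $y\neq x$.
Finally, non-adjacent vertices $x,y\in V(G)$ are both adjacent to~$w_{\{x,y\}}$.
So~$G'$ has diameter~$2$.

Suppose that~$G$ is coloured with $1,\ldots,k-1$.
Give colour~$k$ to every~$w_S$ and colour~$1$ to~$z$, and give each~$\hat{x}$ a colour less than~$k$ that differs from the colour of~$x$.
This is a $k$-colouring of~$G'$.
Conversely, take a $k$-colouring of~$G'$, where we may assume that~$z$ has colour~$k$.
Recolour every $x\in V(G)$ of colour~$k$ with the colour of~$w_{N(x)}$.
The new colour is not~$k$ and does not appear on~$N(x)$.
As the recoloured vertices are pairwise non-adjacent, we obtain a $(k-1)$-colouring of~$G$.\qed
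\end{proof}

\section{Colour Classes in Graphs of Diameter~$2$}\label{s-classes}

In this section we show how to list a colour class of every $3$-colouring.
Our algorithm has two stages.
The first stage runs as long as there are ten vertices that can be coloured independently of each other.
However we colour these vertices, a certain number of components is halved, so this stage has logarithmic depth.
In the second stage there are no such vertices, and we use this to bound the size of a binary search tree.

Let $G=(V,E)$ be a graph of diameter at most~$2$ on $n\geq 3$ vertices.
A {\em precolouring} is any set $\rho\subseteq V\times\{1,2,3\}$.
If $(v,c)\in\rho$, then we say that~$\rho$ gives colour~$c$ to~$v$.
We view maps from subsets of~$V$ to $\{1,2,3\}$ as precolourings, and we write $\rho+(v,c)$ for $\rho\cup\{(v,c)\}$.
The {\em closure}~$\cl(\rho)$ is obtained by applying the following rule exhaustively.

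\medskip
\noindent
{\bf Propagation Rule.} If two neighbours of a vertex~$v$ have been given different colours, then give the third colour to~$v$.

\medskip
\noindent
We say that~$\rho$ is {\em consistent} if~$\cl(\rho)$ gives at most one colour to each vertex and does not give the same colour to two adjacent vertices.
We say that~$\rho$ is {\em viable} if for every $v\in V$ there is a colour~$c$ such that $\rho+(v,c)$ is consistent.
Viability can be tested in~$O(n^3)$ time.
We will use the following immediate facts without further comment.
\begin{itemize}
\item Every viable precolouring is consistent.
\item If $\rho\subseteq\cl(\rho')$ and~$\rho'$ is consistent (viable), then~$\rho$ is consistent (viable).
\item If a $3$-colouring of~$G$ contains~$\rho$, then it contains~$\cl(\rho)$, and~$\rho$ is viable.
\end{itemize}

Fix three distinct vertices $z_1,z_2,z_3$, and let $B_c=N(z_c)$ for $c\in\{1,2,3\}$.
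Until the proof of Theorem~\ref{t-classes}, we only consider the closure, consistency or viability of precolourings that contain $\rho_0=\{(z_1,1),(z_2,2),(z_3,3)\}$.

For a consistent precolouring~$\rho$ and a colour~$c$, let~$X_c(\rho)$ be the set of vertices that have a neighbour of colour~$c$ in~$\cl(\rho)$.
Note that $B_c\subseteq X_c(\rho)$.
Let~$\kappa_c(\rho)$ be the number of components of the induced subgraph~$G[X_c(\rho)]$.

\begin{lemma}\label{l-comp}
Let $\rho\subseteq\rho'$ be consistent precolourings and let~$c$ be a colour.
\begin{enumerate}[(i)]
\item Every component of~$G[X_c(\rho)]$ contains a vertex of~$B_c$.
\item Every component of~$G[X_c(\rho')]$ contains a component of~$G[X_c(\rho)]$. In particular, $1\leq\kappa_c(\rho')\leq\kappa_c(\rho)\leq n$.
\item Suppose that~$G[X_c(\rho)]$ has a path from~$y$ to~$q$ and that~$\cl(\rho')$ colours~$y$. Then~$\cl(\rho')$ colours~$q$, and it colours~$y$ and~$q$ alike if and only if the path has even length.
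\end{enumerate}
\end{lemma}

\begin{proof}
Let $v\in X_c(\rho)$.
As~$\rho$ is consistent, $v\neq z_c$.
As~$G$ has diameter at most~$2$, either $v\in B_c$ or~$v$ has a neighbour in~$B_c$.
This proves~(i).
Statement~(ii) follows from~(i) applied to~$\rho'$, since $\emptyset\neq B_c\subseteq X_c(\rho)\subseteq X_c(\rho')$.
For~(iii), every vertex of the path has a neighbour of colour~$c$ in~$\cl(\rho')$.
So the Propagation Rule colours the path alternately with the other two colours.\qed
\end{proof}

\begin{definition}
A set $S\subseteq V$ is {\em free} for~$\rho$ if $\rho\cup\sigma$ is viable for every map $\sigma:S\to\{1,2,3\}$.
\end{definition}

\noindent
Subsets of free sets are free.
Moreover, if $\rho\subseteq\rho'$, then every set that is free for~$\rho'$ is free for~$\rho$.
The next lemma is the heart of our proof.

\begin{lemma}\label{l-half}
Let~$S$ be a set of four vertices that is free for~$\rho$, let~$c$ be a colour and let $\rho'=\rho\cup\{(h,c)\;|\;h\in S\}$.
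Then $\kappa_c(\rho')\leq\frac{1}{2}\kappa_c(\rho)$.
\end{lemma}

\begin{proof}
We may assume that $c=3$.
Let~$C$ be a component of~$G[X_3(\rho)]$.
By Lemma~\ref{l-comp}(ii), it suffices to show that the component of~$G[X_3(\rho')]$ containing~$C$ also contains a vertex of $X_3(\rho)\setminus C$.
By Lemma~\ref{l-comp}(i), we can choose a vertex $y\in C\cap B_3$.

\clm{1}{There are a colour $a\in\{1,2\}$ and distinct vertices $h,h'\in S$ such that $\rho_{ij}=\rho\cup\{(y,a),(h,i),(h',j)\}$ is consistent for all $i,j\in\{1,2,3\}$.}
Let $S=\{h_1,h_2,h_3,h_4\}$.
Suppose that the claim fails for $a=1$, $h=h_1$ and $h'=h_2$.
Then there is a map~$\sigma$ on $\{h_1,h_2\}$ such that $\rho\cup\sigma+(y,1)$ is not consistent.
Let~$\sigma'$ be any map on $\{h_3,h_4\}$.
As $\rho\cup\sigma\cup\sigma'$ is viable, it remains consistent when we give some colour to~$y$.
This colour is not~$1$ by the choice of~$\sigma$, and it is not~$3$ because~$y$ is adjacent to~$z_3$.
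Hence $\rho\cup\sigma'+(y,2)$ is consistent, and the claim holds for $a=2$, $h=h_3$ and $h'=h_4$.
This proves Claim~1.

\medskip
\noindent
The rest of the argument is symmetric in the colours~$1$ and~$2$, so we may assume that $a=1$.
We find three vertices $w,w',q$ in turn.
Their colours are recorded in Table~\ref{t-walk}.

The vertices~$y$ and~$h$ are distinct, as~$\rho_{21}$ colours them differently.
They are non-adjacent, as~$\rho_{11}$ colours them alike.
So they have a common neighbour~$w$.
It has colour~$3$ in each~$\cl(\rho_{2j})$ and colour~$2$ in each~$\cl(\rho_{3j})$.

The vertices~$w$ and~$h'$ are coloured differently by~$\cl(\rho_{21})$ and alike by~$\cl(\rho_{23})$.
So they too are distinct and non-adjacent, and have a common neighbour~$w'$.
It has colour~$2$ in~$\cl(\rho_{21})$, colour~$3$ in~$\cl(\rho_{31})$ and colour~$1$ in~$\cl(\rho_{33})$.

The vertices~$w'$ and~$z_3$ are coloured differently by~$\cl(\rho_{33})$ and alike by~$\cl(\rho_{31})$.
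So they have a common neighbour~$q$.
It has colour~$1$ in~$\cl(\rho_{21})$ and colour~$2$ in~$\cl(\rho_{33})$.

\begin{table}[h]
\centering
\setlength{\tabcolsep}{8pt}
\begin{tabular}{|l|ccc|ccc|}
\hline
& $y$ & $h$ & $h'$ & $w$ & $w'$ & $q$\\
\hline
$\cl(\rho_{21})$ & 1 & 2 & 1 & 3 & 2 & 1\\
$\cl(\rho_{23})$ & 1 & 2 & 3 & 3 & & \\
$\cl(\rho_{31})$ & 1 & 3 & 1 & 2 & 3 & \\
$\cl(\rho_{33})$ & 1 & 3 & 3 & 2 & 1 & 2\\
\hline
\end{tabular}
\vspace*{2mm}
\caption{The colours in the proof of Lemma~\ref{l-half}. Empty entries are not needed.}\label{t-walk}
\end{table}

Thus~$y$ and~$q$ are coloured alike by~$\cl(\rho_{21})$ and differently by~$\cl(\rho_{33})$.
By Lemma~\ref{l-comp}(iii), we have $q\notin C$, although $q\in B_3\subseteq X_3(\rho)$.
On the other hand, $y,w,w',q$ are adjacent to $z_3,h,h',z_3$, respectively, and~$\rho'$ gives colour~$3$ to each of the latter vertices.
So $y,w,w',q$ is a walk in~$G[X_3(\rho')]$, as required.\qed
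\end{proof}

We call a precolouring {\em reduced} if it is viable and has no free set of size~$10$.
Any viable precolouring that contains a reduced one is also reduced.
The first stage of our algorithm is as follows.

\begin{lemma}\label{l-stage1}
In~$O(n^{61})$ time we can find at most~$n^{48}$ reduced precolourings such that every $3$-colouring of~$G$ that contains~$\rho_0$ contains one of them.
\end{lemma}

\begin{proof}
If~$\rho_0$ is not viable, then we return nothing.
Otherwise we build a search tree with root~$\rho_0$.
If a node~$\rho$ has a free set~$S$ of size~$10$, then we choose one such set, and the children of~$\rho$ are the~$3^{10}$ precolourings $\rho\cup\sigma$ with $\sigma:S\to\{1,2,3\}$.
These are all viable, so the leaves are reduced.
Every $3$-colouring that contains~$\rho_0$ contains a leaf.

Each map~$\sigma$ uses some colour~$c$ on at least four vertices of~$S$.
By Lemmas~\ref{l-comp}(ii) and~\ref{l-half}, the value of~$\kappa_c$ at $\rho\cup\sigma$ is at most half its value at~$\rho$, and the other two values do not increase.
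The product $\kappa_1\kappa_2\kappa_3$ always lies between~$1$ and~$n^3$.
Hence the tree has depth at most $3\log_2 n$, and so it has at most $3^{30\log_2 n}\leq n^{48}$ leaves.
Each node can be processed in~$O(n^{13})$ time.\qed
\end{proof}

We say that a precolouring~$\rho$ {\em settles} a set of vertices if~$\cl(\rho)$ colours all of them.
The aim of the second stage is to settle two of the sets $B_1,B_2,B_3$.
Claim~2 below is a version of the inductive step in the lemma of Sauer and Shelah~\cite{Sa72,Sh72}, in the form due to Pajor~\cite{Pa85}.
Shattered sets were used as a measure of progress, in the setting of learning theory, by Alon et~al.~\cite{AHHM21}.

\begin{lemma}\label{l-stage2}
Let~$\rho$ be reduced and let $a,b$ be distinct colours.
In~$O(n^{233})$ time we can find~$O(n^{210})$ reduced precolourings, each of which contains~$\rho$ and settles~$B_a$ or~$B_b$, such that every $3$-colouring of~$G$ that contains~$\rho$ contains one of them.
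\end{lemma}

\begin{proof}
Let~$c$ be the third colour.
Let $d_i=a$ for odd~$i$ and $d_i=b$ for even~$i$.
Consider a sequence $(x_1,\ldots,x_s)$ of vertices with $x_i\in B_{d_i}$ for every~$i$.
We say that a precolouring~$\tau$ {\em shatters} this sequence if
\[\tau\cup\{(x_1,e_1),\ldots,(x_s,e_s)\}\]
is viable for all~$2^s$ choices of colours $e_1\neq d_1,\ldots,e_s\neq d_s$.
Every viable precolouring shatters the empty sequence.
If~$\tau$ shatters a sequence, then it shatters each initial segment, and so does every precolouring between~$\rho_0$ and~$\tau$.

\clm{1}{No reduced precolouring shatters a sequence of length~$20$.}
Suppose that~$\tau$ shatters $(x_1,\ldots,x_{20})$.
For $1\leq i\leq 10$, the vertex~$x_{2i-1}$ may be given colour~$b$ or~$c$, and~$x_{2i}$ may be given colour~$a$ or~$c$.
These two vertices can thus be coloured differently and can be coloured alike.
So they are distinct and non-adjacent, and they have a common neighbour~$h_i$.
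Colouring them $(b,c)$, $(c,a)$ or $(b,a)$ makes the Propagation Rule give~$h_i$ colour~$a$, $b$ or~$c$, respectively.
Hence, for any colours $c_1,\ldots,c_{10}$, the set $\tau\cup\{(h_1,c_1),\ldots,(h_{10},c_{10})\}$ lies in the closure of a viable precolouring, and is therefore viable.
It follows that $h_1,\ldots,h_{10}$ are distinct and form a free set for~$\tau$.
This proves Claim~1.

\medskip
\noindent
The {\em level} of a reduced precolouring is the maximum length of a sequence that it shatters.
By Claim~1, the level is at most~$19$.

We build a search tree with root~$\rho$.
Let~$\tau$ be a node of level~$s$ and let $d=d_{s+1}$.
If~$\tau$ settles~$B_d$, then we output~$\tau$ and give it no children.
Otherwise we choose a vertex $x\in B_d$ that is not coloured by~$\cl(\tau)$.
The children of~$\tau$ are then those of the two precolourings $\tau+(x,e)$ with $e\neq d$ that are viable.

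All nodes are reduced, and the level of a child is at most that of its parent.
No $3$-colouring that contains~$\rho_0$ gives colour~$d$ to a vertex of~$B_d$.
So every $3$-colouring that contains~$\rho$ contains a node that we output.
Each step colours a new vertex, so every path down the tree has at most~$n$ nodes.

\clm{2}{If a node has level~$s$, then no sequence of length~$s$ is shattered by two of its children.}
Indeed, if both children shatter $(x_1,\ldots,x_s)$, then the node itself shatters $(x_1,\ldots,x_s,x)$, where~$x$ is the vertex on which we branched.
This proves Claim~2.

\medskip
\noindent
Let~$N_s$ be the maximum number of nodes in the subtree below a node of level at most~$s$, counting that node itself.
We set $N_s=0$ if there is no such node; in particular $N_{-1}=0$.
Consider a subtree whose root has level~$s$, and let~$A$ be the set of its nodes of level~$s$.
By Claim~2, the nodes of this subtree that shatter a given sequence of length~$s$ lie on one path down from its root.
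There are at most~$n^s$ sequences, so $|A|\leq n^{s+1}$.
The set~$A$ forms a tree that contains the root, and every node has at most two children.
So deleting~$A$ leaves at most $|A|+1$ subtrees, whose roots have level at most $s-1$.
Therefore
\[N_s+1\leq (n^{s+1}+1)(N_{s-1}+1),\]
and so $N_{19}\leq\prod_{j=1}^{20}(n^j+1)=O(n^{210})$.
We can compute the level and the children of a node in~$O(n^{23})$ time.\qed
\end{proof}

We can now prove our structural theorem.

\begin{theorem}\label{t-classes}
Let~$G$ be a graph of diameter at most~$2$ on~$n$ vertices.
In~$O(n^{500})$ time we can find a family~${\cal I}$ of~$O(n^{471})$ subsets of~$V(G)$ such that every $3$-colouring of~$G$ has a colour class that belongs to~${\cal I}$.
\end{theorem}

\begin{proof}
We put the empty set in~${\cal I}$.
This deals with the colourings that do not use all three colours, and in particular with the case $n\leq 2$.
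Every other $3$-colouring contains~$\rho_0$ for some choice of $(z_1,z_2,z_3)$.
We consider each of these~$O(n^3)$ choices.

We first apply Lemma~\ref{l-stage1}.
To each resulting precolouring we apply Lemma~\ref{l-stage2} with the colours~$1$ and~$2$.
Each precolouring obtained settles~$B_d$ for some $d\in\{1,2\}$, and we apply Lemma~\ref{l-stage2} to it with the two colours other than~$d$.
In total we obtain $O(n^{3+48+210+210})=O(n^{471})$ precolourings, in~$O(n^{500})$ time.
Every $3$-colouring that uses all three colours contains one of them.

Let~$\rho$ be one of these precolourings.
It settles~$B_a$ and~$B_b$ for two distinct colours~$a$ and~$b$.
Let~$c$ be the third colour.
We add to~${\cal I}$ the set~$I$ of vertices that have colour~$c$ in~$\cl(\rho)$.
It remains to show that $\varphi^{-1}(c)=I$ for every $3$-colouring~$\varphi$ that contains~$\rho$.

As $\cl(\rho)\subseteq\varphi$, we have $I\subseteq\varphi^{-1}(c)$.
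Now suppose that $\varphi(v)=c$, so $v\notin\{z_a,z_b\}$.
If $v\in B_a\cup B_b$, then~$\cl(\rho)$ colours~$v$, and so $v\in I$.
Otherwise~$v$ has a neighbour $p\in B_a$ and a neighbour $p'\in B_b$.
Then $\varphi(p)=b$ and $\varphi(p')=a$.
Both~$p$ and~$p'$ are coloured by~$\cl(\rho)$, so $v\in I$ by the Propagation Rule.\qed
\end{proof}

\section{Square-free Targets}\label{s-square}

In this section we describe the $H$-colourings of a graph of diameter~$2$ for every square-free graph~$H$.
We distinguish two cases, according to whether the colours that are used include a universal one.
If they do not, then we show that the colouring is determined by one vertex of each colour.
For this we need the Friendship Theorem of Erd\H{o}s, R\'enyi and S\'os.

\begin{lemma}[\cite{ERS66}]\label{l-friend}
If every two distinct vertices of a finite graph have exactly one common neighbour, then the graph has a universal vertex.
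\end{lemma}

\begin{lemma}\label{l-rigid}
Let~$F$ be a fixed square-free graph of diameter~$2$ with no universal vertex.
Let~$G$ be a graph of diameter at most~$2$, and let $z_c\in V(G)$ for each $c\in V(F)$.
Then~$G$ has at most one $F$-colouring~$\varphi$ with $\varphi(z_c)=c$ for all~$c$, and we can find it, or show that there is none, in polynomial time.
\end{lemma}

\begin{proof}
We adapt the Propagation Rule to~$F$: if two neighbours of a vertex~$v$ have been given different colours, then give~$v$ the common neighbour of these colours in~$F$.
Call a set of pairs in $V(G)\times V(F)$ {\em consistent} if, when we apply this rule exhaustively, the required common neighbour always exists, no vertex gets two colours, and adjacent coloured vertices get adjacent colours.
Every subset of an $F$-colouring is consistent.

Let $\rho=\{(z_c,c)\;|\;c\in V(F)\}$.
We will show that for each $y\in V(G)$ there is at most one colour~$\alpha$ such that $\rho+(y,\alpha)$ is consistent.
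This suffices, since we can compute these colours and test whether they form an $F$-colouring.
We start with a property of~$F$.

\clm{1}{If~$\alpha$ and~$x$ are adjacent in~$F$, then~$x$ has a neighbour outside~$N[\alpha]$.}
Suppose not.
If $N(x)=\{\alpha\}$, then~$\alpha$ is universal.
So, as~$F$ is square-free, $N(x)=\{\alpha,t\}$ for a neighbour~$t$ of~$\alpha$.
Then $V(F)=N[\alpha]\cup N[t]$.
As neither~$\alpha$ nor~$t$ is universal, there are vertices $u\in N(\alpha)\setminus N[t]$ and $v\in N(t)\setminus N[\alpha]$.
If~$u$ and~$v$ are adjacent, then $\alpha uvt$ is a $4$-cycle.
Otherwise they have a common neighbour $w\notin\{\alpha,t\}$.
As~$w$ is adjacent to~$\alpha$ or~$t$, one of $\alpha wvt$ and $twu\alpha$ is a $4$-cycle.
This contradiction proves Claim~1.

\medskip
\noindent
Suppose that some vertex of~$G$ has two consistent colours, and let~$\varphi_1$ and~$\varphi_2$ be the two partial colourings obtained by propagation.
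Call a pair $\{\alpha,\beta\}$ of distinct colours {\em ambiguous} if some vertex has one of these colours in~$\varphi_1$ and the other in~$\varphi_2$.
If~$\alpha$ and~$\beta$ have a common neighbour, then it is unique, and we call it the {\em centre} of the pair.

\clm{2}{Let $\{\alpha,\beta\}$ be ambiguous and let $d\notin\{\alpha,\beta\}$ be a colour that is not its centre. Then~$\alpha$ and~$d$ have a common neighbour~$\alpha'$, and~$\beta$ and~$d$ have a common neighbour~$\beta'$. If $\alpha'\neq\beta'$, then $\{\alpha',\beta'\}$ is ambiguous and has centre~$d$.}
Let~$y$ be a vertex that has the colours~$\alpha$ and~$\beta$ in the two partial colourings.
Both of them give colour~$d$ to~$z_d$, so~$y$ is neither equal nor adjacent to~$z_d$.
Hence~$y$ and~$z_d$ have a common neighbour.
Propagation colours this neighbour in both~$\varphi_1$ and~$\varphi_2$, and we take its two colours as~$\alpha'$ and~$\beta'$.
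This proves Claim~2.

\medskip
\noindent
Call a colour {\em active} if it belongs to an ambiguous pair that has a centre.
Active colours exist.
Indeed, if an ambiguous pair has no centre, then we apply Claim~2 with any third colour~$d$, and we must have $\alpha'\neq\beta'$.

\clm{3}{Let $\{\alpha,\beta\}$ be ambiguous with centre~$c$, and let $x\in N(\alpha)\setminus\{c\}$. Then the edge~$\alpha x$ lies in a triangle. Moreover, $x$ belongs to an ambiguous pair whose centre is outside~$N[\alpha]$.}
If $x=\beta$, then $\alpha\beta c$ is a triangle.
Otherwise the triangle is given by Claim~2 with $d=x$.
For the second statement, use Claim~1 to choose $d\in N(x)\setminus N[\alpha]$.
As $x\neq c$, the colour~$x$ is not adjacent to~$\beta$.
Hence $d\notin\{\alpha,\beta,c\}$, and we can apply Claim~2.
Here $\alpha'=x$, and $\beta'\neq x$ because~$\beta'$ is adjacent to~$\beta$.
So $\{x,\beta'\}$ is ambiguous with centre~$d$.
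This proves Claim~3.

\clm{4}{If~$\alpha$ is active, then every edge incident with~$\alpha$ lies in a triangle and every neighbour of~$\alpha$ is active.}
Let $\{\alpha,\beta\}$ be ambiguous with centre~$c$.
By Claim~3, it suffices to find an ambiguous pair that contains~$\alpha$ and has a centre other than~$c$.
By Claim~1, we can choose $x\in N(\alpha)\setminus N[c]$.
By Claim~3, there is a triangle $\alpha xe$ and an ambiguous pair $\{x,\beta'\}$ with a centre $d\notin N[\alpha]$.
As~$x$ is not adjacent to~$c$, we have $e\neq c$.
The colour~$\beta'$ is not adjacent to~$\alpha$, as otherwise~$x$ and~$\beta'$ would be two common neighbours of~$\alpha$ and~$d$.
Hence $e\notin\{x,\beta',d\}$, and we can apply Claim~2 to the pair $\{x,\beta'\}$ and the colour~$e$.
The common neighbour of~$x$ and~$e$ is~$\alpha$, whereas the common neighbour of~$\beta'$ and~$e$ is not~$\alpha$.
So~$\alpha$ belongs to an ambiguous pair with centre~$e$.
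This proves Claim~4.

\medskip
\noindent
As~$F$ is connected, Claim~4 shows that every colour is active and that every edge of~$F$ lies in a triangle.
As~$F$ is square-free and has diameter~$2$, every two distinct vertices of~$F$ then have exactly one common neighbour.
By Lemma~\ref{l-friend}, $F$ has a universal vertex, a contradiction.\qed
\end{proof}

The remaining colourings come in families of the following simple form.

\begin{definition}
For $c\in V(H)$ and $I\subseteq V(G)$, the {\em cube} $Q(c,I)$ is the set of $H$-colourings of~$G$ that give colour~$c$ to every vertex of~$I$ and a colour adjacent to~$c$ to every other vertex.
\end{definition}

\begin{theorem}\label{t-cubes}
Let~$H$ be a fixed square-free graph.
Given a graph~$G$ of diameter at most~$2$, we can find in polynomial time a set~${\cal P}$ of pairs $(c,I)$ and a set~${\cal E}$ of $H$-colourings of~$G$ such that every $H$-colouring of~$G$ belongs to~${\cal E}$ or to a cube $Q(c,I)$ with $(c,I)\in{\cal P}$.
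\end{theorem}

\begin{proof}
We may assume that~$G$ has at least two vertices.
Let~${\cal I}$ be the family given by Theorem~\ref{t-classes}.
For each set $C\subseteq V(H)$ with $|C|\geq 2$, we deal with the $H$-colourings~$\varphi$ whose image is exactly~$C$.
Let $F=H[C]$.
If there is such a colouring, then~$F$ has diameter at most~$2$, so we ignore all other sets~$C$.

First suppose that~$F$ has no universal vertex.
We try all $O(n^{|C|})$ ways to choose a vertex~$z_c$ for each $c\in C$, and we add the colourings found by Lemma~\ref{l-rigid} to~${\cal E}$.

Now suppose that~$F$ has a universal vertex~$\gamma$.
As~$F$ is square-free, every component of $F-\gamma$ is a single vertex or an edge.
We call these components {\em petals}.
If there is only one petal, then~$F$ is~$K_2$ or~$K_3$.
If $F=K_2$, then the connected graph~$G$ has at most two $F$-colourings, which we add to~${\cal E}$.
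If $F=K_3$, then by Theorem~\ref{t-classes} it suffices to add to~${\cal P}$ all pairs $(c,I)$ with $c\in C$ and $I\in{\cal I}$.

Finally, suppose that there are at least two petals.
As~$\varphi$ belongs to $Q(\gamma,\varphi^{-1}(\gamma))$, it suffices to find polynomially many candidates for~$\varphi^{-1}(\gamma)$.
Let~$\pi$ be a $3$-colouring of~$F$ with $\pi(\gamma)=3$.
Let~$\pi'$ be obtained from~$\pi$ by exchanging the colours~$1$ and~$2$ on one petal~$D$.
Then $\pi\circ\varphi$ and $\pi'\circ\varphi$ are $3$-colourings of~$G$, and in both of them the class of colour~$3$ is~$\varphi^{-1}(\gamma)$.

So either $\varphi^{-1}(\gamma)\in{\cal I}$, or there are $i,j\in\{1,2\}$ such that~${\cal I}$ contains both the class~$I$ of colour~$i$ in $\pi\circ\varphi$ and the class~$I'$ of colour~$j$ in $\pi'\circ\varphi$.
In the latter case let~$X$ be the symmetric difference of~$I$ and~$I'$.
If $i=j$, then $X=\varphi^{-1}(D)$.
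If $i\neq j$, then~$X$ is the preimage of the union of the other petals.
In both cases~$X$ is a non-empty preimage of a union of petals.

We claim that~$\varphi^{-1}(\gamma)$ is the set of vertices outside~$X$ that have a neighbour in~$X$.
Every such vertex has colour~$\gamma$, as there are no edges between different petals.
Conversely, let $\varphi(v)=\gamma$, so $v\notin X$, and choose $x\in X$.
If~$v$ is not adjacent to~$x$, then they have a common neighbour~$w$.
As $\varphi(w)\neq\gamma$, the colours of~$w$ and~$x$ lie in the same petal, so $w\in X$.
This proves the claim.
We thus have at most $|{\cal I}|+|{\cal I}|^2$ candidates~$J$ for~$\varphi^{-1}(\gamma)$, and we add the pairs $(\gamma,J)$ to~${\cal P}$.\qed
\end{proof}

\section{Optimisation and Counting}\label{s-weights}

We now prove our main result.

\begin{theorem}\label{t-main}
For every square-free graph~$H$, the problems {\sc Minimum Cost $H$-Colouring} and {\sc Weighted \#$H$-Colouring} are polynomial-time solvable for graphs of diameter at most~$2$.
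\end{theorem}

\begin{proof}
Let $(G,w)$ be an instance of either problem, and compute~${\cal P}$ and~${\cal E}$ as in Theorem~\ref{t-cubes}.
Consider a cube $Q(c,I)$.
If~$I$ is not independent, then the cube is empty.
Otherwise its members are obtained by choosing, independently for each component of $G-I$, an $H[N(c)]$-colouring of that component.
As~$H$ is square-free, $H[N(c)]$ has maximum degree at most~$1$.
So such a colouring of a component is determined by the colour of any one vertex, and we can list the at most~$|V(H)|$ possibilities.

To find a cheapest member of $Q(c,I)$, we take a cheapest possibility for each component.
Comparing the results over all $(c,I)\in{\cal P}$ with the members of~${\cal E}$ solves {\sc Minimum Cost $H$-Colouring}.

For counting, let $w(\varphi)=\prod_v w(v,\varphi(v))$.
The sum $Z(c,I)$ of~$w(\varphi)$ over $Q(c,I)$ factorises over the vertices of~$I$ and the components of $G-I$, so it can be computed in polynomial time.
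It remains to account for overlaps.
Let $(c,I)$ and $(c',I')$ be distinct pairs in~${\cal P}$.
If $c=c'$, then their cubes are disjoint.
If $c\neq c'$, then a colouring in both cubes uses~$c$ on~$I$, uses~$c'$ on~$I'$ and uses the unique common neighbour of~$c$ and~$c'$ on every other vertex.
So there is at most one such colouring, and if it exists, then we add it to the set~${\cal E}$.

Now every $H$-colouring outside~${\cal E}$ lies in $Q(c,I)$ for exactly one pair $(c,I)\in{\cal P}$.
For $\varphi\in{\cal E}$, let~$m(\varphi)$ be the number of pairs in~${\cal P}$ whose cube contains~$\varphi$.
Then the required sum is
\[\sum_{(c,I)\in{\cal P}}Z(c,I)+\sum_{\varphi\in{\cal E}}\bigl(1-m(\varphi)\bigr)\,w(\varphi),\]
which we can evaluate in polynomial time.\qed
\end{proof}

\begin{corollary}\label{c-oct}
For graphs of diameter at most~$d$, {\sc Independent Odd Cycle Transversal} is polynomial-time solvable if $d\leq 2$ and \NP-complete if $d\geq 3$.
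\end{corollary}

\begin{proof}
For $d\leq 2$, apply Theorem~\ref{t-main} with $H=K_3$, where colour~$1$ costs~$1$ and the other colours cost~$0$.
For $d\geq 3$, setting $k=n$ gives {\sc $3$-Colouring}, which is \NP-complete~\cite{MS16}.\qed
\end{proof}

\noindent
The algorithm for $d\leq 2$ clearly also allows vertex weights.

\section{Conclusions}\label{s-con}

We proved that the $H$-colourings of a graph of diameter~$2$ have a description of polynomial size whenever~$H$ is square-free, and that this description supports exact optimisation and counting.
Table~\ref{t-table} shows the consequences for the comparison proposed in~\cite{BDFJP19}.
When the diameter is bounded, {\sc Independent Feedback Vertex Set}, {\sc Independent Odd Cycle Transversal} and {\sc $3$-Colouring} all become hard at the same point.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
& $d=2$ & $d\geq 3$\\
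\hline
{\sc Independent Feedback Vertex Set} & P~\cite{BDFJP18} & \NP-hard~\cite{BDFJP18}\\
\hline
{\sc Independent Odd Cycle Transversal} & P & \NP-hard~\cite{MS16}\\
\hline
{\sc List $3$-Colouring} & P & \NP-hard~\cite{MS16}\\
\hline
{\sc Minimum Cost $K_3$-Colouring} & P & \NP-hard~\cite{MS16}\\
\hline
{\sc Weighted \#$K_3$-Colouring} & P & \NP-hard~\cite{MS16}\\
\hline
{\sc $k$-Colouring}, $k\geq 4$, triangle-free inputs & \NP-hard & \NP-hard\\
\hline
\end{tabular}
\vspace*{2mm}
\caption{Complexity for graphs of diameter at most~$d$. The entry P means that there is a polynomial-time algorithm. Entries without a reference follow from Theorems~\ref{t-hard} and~\ref{t-main}.}\label{t-table}
\end{table}

Our exponents are far too large for practical use, and we made no attempt to optimise them.
The characterisation of Yang and Yuan~\cite{YY06} describes an independent feedback vertex set by at most five vertices, except when deleting one vertex already makes the graph bipartite.
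It would be interesting to know whether every $3$-colouring of a graph of diameter~$2$ similarly has a colour class that is determined, through propagation, by a bounded number of coloured vertices.

Theorem~\ref{t-main} is not a classification of all targets.
Some condition on~$H$ is needed, as the case $H=K_4$ shows, but some targets that contain a $4$-cycle are tractable.
For example, adding a vertex with the same neighbourhood as an existing vertex of~$H$ does not affect either problem, as the two colours can be merged by adjusting the weights.
We leave the full classification open.

Finally, our arguments rely on the existence of common neighbours, so they do not address the questions on $P_r$-free graphs raised in~\cite{BDFJP19}.
A natural next class consists of the graphs that do not have~$k$ vertices at pairwise distance at least~$3$.
For $k=2$ these are the graphs of diameter at most~$2$, and for larger~$k$ they include all graphs that have a dominating set of size less than~$k$.
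Is {\sc $3$-Colouring} polynomial-time solvable on this class for every fixed~$k$?

\end{document}
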